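\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\QM}{\mathrm{QM}}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\title{A G\"ottsche--Yau--Zaslow formula with tangency conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the universal generating series of nodal curves on a smooth projective surface
with arbitrary tangency conditions along a smooth divisor. The formula covers every number of
nodes and every order of contact. It is read off from one explicit sum of theta functions, a
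KdV tau function with infinitely many solitons on the Lam\'e potential. For nodal curves on
surfaces, this answers Tzeng's question about a closed form. It extends De Jonqui\`eres' formula
and the G\"ottsche--Yau--Zaslow formula, and gives all of Block's relative node polynomials.
We also prove that the series attached to assigned tangencies, and to the degree of the line
bundle on the divisor, have quasimodular coefficients up to powers of the derivative of $G_2$.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{History of the problem}
Caporaso and Harris \cite{CH} counted $\delta$-nodal plane curves of degree $d$ by enlarging the
problem. Their recursion involves the numbers $N^{d,\delta}(\alpha,\beta)$ of such curves with
prescribed contacts along a line. Vakil \cite{Va} extended it to Hirzebruch surfaces.

Without tangency conditions, G\"ottsche \cite{Go} predicted that the number of $\delta$-nodal
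curves in a sufficiently ample linear system is a universal polynomial in Chern numbers. This
was proved by Tzeng \cite{Tz1} and by Kool, Shende and Thomas \cite{KST}. Together with the work
of Bryan and Leung \cite{BL}, it gives the G\"ottsche--Yau--Zaslow formula. That formula expresses
the generating series through quasimodular forms and two further series $B_1$ and $B_2$, which
the recent account \cite{BD} still lists as unknown.

Less is known with tangency conditions. The case $\delta=0$ is De Jonqui\`eres' formula. Block
\cite{Bl} proved that the Caporaso--Harris invariants are governed by relative node polynomials,
and computed these for $\delta\le6$. Tzeng \cite{Tz2} proved that on any surface the generating
series is a product of powers of universal series. She asked whether it has a closed form, and
whether quasimodular forms occur in it \cite[Section 7]{Tz2}. To our knowledge, beyond the case
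$\delta=0$ these series have only been computed order by order in $\delta$. In this paper we
determine all of them.

\subsection{Tangency conditions and the universal series}
Let $S$ be a smooth complex projective surface with canonical class $K$. Let $D\subset S$ be a
smooth divisor and $L$ a line bundle. Let $\alpha=(\alpha_1,\alpha_2,\dots)$ and
$\beta=(\beta_1,\beta_2,\dots)$ be sequences of nonnegative integers with
$\sum k(\alpha_k+\beta_k)=LD$. We consider $\delta$-nodal curves in $|L|$ which are smooth along
$D$ and have contact of order $k$ with $D$ at $\alpha_k$ assigned and $\beta_k$ unassigned points.
Let $N^\delta(\alpha,\beta)$ be the number of them in a general linear subsystem of the
appropriate dimension. We put $y_1=1$ and $y^\beta=\prod y_k^{\beta_k}$.

By \cite[Theorem 6.5]{Tz2}, there are universal series $A_5,A_6,A_7,P_1,P_2,\dots$ in
$\QQ[[z,y_2,y_3,\dots]]$, with constant term $1$, such that $N^\delta(\alpha,\beta)$ is the
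coefficient of $z^\delta y^\beta$ in
\begin{equation}\label{eq:tzeng}
T_\alpha(S,D,L)=T(S,L)\,A_5^{D^2}A_6^{LD}A_7^{DK}\prod_kP_k^{\alpha_k}
\end{equation}
whenever $L$ is $(3\delta+\sum_{k\ge1}k\alpha_k+\sum_{k\ge2}k\beta_k+2)$-very ample. Here
$T(S,L)=T_0(S,D,L)|_{y_2=y_3=\dots=0}$ is the series without tangency conditions.

Let $G_2,G_4,G_6$ be the Eisenstein series $G_k=\text{const}+\sum_{m,n\ge1}m^{k-1}q^{mn}$, with
constant terms $-\frac1{24},\frac1{240},-\frac1{504}$. Let $\Delta=q\prod(1-q^n)^{24}$, and let a
dot denote $q\,d/dq$. The G\"ottsche--Yau--Zaslow formula \cite{Tz1} states that for
$z=\dot G_2$,
\begin{equation}\label{eq:gyz}
T(S,L)=\frac{(z/q)^{\chi(L)}B_1^{K^2}B_2^{LK}}{(\Delta\ddot G_2/q^2)^{\chi(\mathcal O_S)/2}}.
\end{equation}

\subsection{Main results}
A prime denotes $t\,d/dt$. Put
$$\theta(t)=\sum_{n\in\ZZ}(-1)^nq^{n(n-1)/2}t^n,\qquad f(t)=\frac{t}{(1-t)^2}=\sum_{k\ge1}kt^k.$$
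For $k\ge2$, let $\xi_k\in\QQ[[q]]$ be the unique solution of
$$\frac{\theta'(\xi_k)}{\theta(\xi_k)}=\frac{k+1}2,\qquad \xi_k=\frac{k+1}{k-1}+O(q).$$
With variables $c=(c_2,c_3,\dots)$, define
\begin{equation}\label{eq:tau}
\tau(t)=\sum_I\ \prod_{k\in I}\frac{qc_k}{t^k}\prod_{\substack{k,l\in I\\k<l}}
\left(\frac{\xi_l\,\theta(\xi_k/\xi_l)}{\theta(\xi_k\xi_l)}\right)^{2}
\theta\Big(t\prod_{k\in I}\xi_k^2\Big),
\end{equation}
where $I$ runs over the finite subsets of $\{2,3,\dots\}$. The coefficient of each monomial in
$q,c$ is a Laurent polynomial in $t$, and $\tau\equiv1-t$ modulo $q$. Expanding in
$\QQ((t))[[q,c]]$, we define $C,Y_k,p_k\in\QQ[[q,c]]$ by
\begin{equation}\label{eq:logtau}
\log\tau=\log C-\sum_{k\ge1}\frac{Y_k}{k^2}\,t^{-k}-\sum_{k\ge1}\frac{p_k}{k}\,t^k .
\end{equation}
By Lemma \ref{lem:change}, the substitution
\begin{equation}\label{eq:change}
z=\dot G_2(q),\qquad y_k=z^{k-1}\,Y_k/Y_1^k
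\end{equation}
identifies $\QQ[[z,y]]$ with $\QQ[[q,c]]$. For an element $X$ of this ring, $X^\circ\in\QQ[[q]]$
denotes its value at $y_2=y_3=\dots=0$.

We also need the zeros of $\tau$. Let $w(c)\in\QQ[[q,c]]$ be the series with constant term $1$
such that $\tau(1/w)=0$. Write $\zeta c=(q^k\xi_k^2c_k)_{k\ge2}$ and
$$w_i=q^{i-1}w(\zeta^{i-1}c),\qquad i\ge1 .$$
Let $H_N$ be the determinant of the symmetric $N\times N$ matrix whose $(i,j)$ entry is
$-f''(w_j/w_i)$ for $i<j$, and whose $i$th row has sum $\sum_kk^2Y_kw_i^k$.

\begin{theo}\label{thm:main}
The limit $H=\lim_NH_N/H_N^\circ$ exists in $\QQ[[q,c]]$. Under the substitution
\eqref{eq:change}, for all $S,D,L$ and $\alpha$,
$$T_\alpha(S,D,L)=T(S,L)\left(\frac{qB_2}{Y_1}\right)^{LD}\left(\frac C{B_1}\right)^{D^2}
H^{D(D+K)/2}\prod_kP_k^{\alpha_k},\qquad P_k=\Big(\frac{Y_1}z\Big)^kp_k .$$
Moreover $B_1=C^\circ$ and $B_2=Y_1^\circ/q$.
\end{theo}

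Thus no undetermined series remains in \eqref{eq:tzeng}. For a log Calabi--Yau pair, $H$, $B_1$
and $B_2$ all drop out.

\begin{coro}\label{cor:cy}
If $D\in|-K|$, then
$$T_\alpha(S,D,L)=\frac{(z/q)^{\chi(L)}\,C^{K^2}\,(Y_1/q)^{LK}}
{(\Delta\ddot G_2/q^2)^{\chi(\mathcal O_S)/2}}\prod_kP_k^{\alpha_k}.$$
\end{coro}

In the plane, the formula holds in the whole range of Block's polynomials.

\begin{coro}\label{cor:ch}
If $\sum_{k\ge1}\beta_k\ge\delta$, the Caporaso--Harris invariant $N^{d,\delta}(\alpha,\beta)$ is
the coefficient of $z^\delta y^\beta$ in
$$\Big(\frac zq\Big)^{\binom{d+2}2}\Big(\frac{q}{Y_1B_2^2}\Big)^{d}
\frac{B_1^8\,C}{H\,(\Delta\ddot G_2/q^2)^{1/2}}\prod_kP_k^{\alpha_k}.$$
\end{coro}

The second theorem eliminates the variables $c_k$ from $P_k$ and $A_6$. The Gelfand--Dickey
differential polynomials $R_m(u)$, which are the conserved densities of the KdV equation
\cite{GD}, are defined by
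\begin{equation}\label{eq:GD}
2RR''-(R')^2-4(2u+\lambda)R^2=-4\lambda,\qquad R=1+\sum_{m\ge1}R_m(u)\lambda^{-m}.
\end{equation}
Write $\langle\,\cdot\,\rangle$ for the coefficient of $t^0$, and let $\QM=\QQ[G_2,G_4,G_6]$ be the
ring of quasimodular forms.

\begin{theo}\label{thm:qm}
Let $z=\dot G_2$ and
$$\widetilde u(t)=z\sum_{k\ge1}y_kt^{-k}+\sum_{k\ge1}kP_kt^k .$$
\begin{enumerate}
\item The KdV integrals of $\widetilde u$ are those of the Lam\'e potential. Explicitly, with
$X=\lambda+4G_2$,
\begin{equation}\label{eq:integrals}
\langle R(\widetilde u)\rangle=(\lambda+6G_2)\sqrt{\frac{\lambda}{X^3-5G_4X-\frac7{12}G_6}}\,.
\end{equation}
These equations determine all the $P_k$ by a triangular recursion.
\item Let $\cE=z\partial_z+\sum_j(j-1)y_j\partial_{y_j}$. Then
$\partial_{y_k}\log A_6=(k+\cE)P_k$ for $k\ge2$.
\item The coefficient of every $y^\beta$ in $P_k$ and in $A_6$ lies in $\QM[z^{-1}]$. The series
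$z^kP_k^\circ$ is a sum of quasimodular forms of weight at most $2k+2$.
\end{enumerate}
\end{theo}

\begin{rem}
Tzeng's question also covers higher dimensions and singularities other than nodes, which we do
not treat. We make no modularity claim for $A_5=CH^{1/2}/B_1$ and $A_7=H^{1/2}$.
\end{rem}

\subsection{Outline of the paper}
In Section \ref{sec:hirz} we solve Vakil's recursion by a coefficient formula. This step is close
to the operator forms of the recursion found by Getzler \cite{Ge} and by Cooper and Pandharipande
\cite{CP}. In Section \ref{sec:equi} we evaluate the coefficient by a residue, as in
Lagrange--Good inversion \cite{Good}. This expresses the universal series through the equilibrium
of a half-infinite chain of particles with pair potential $f$. A related locality argument for
long-edge graphs appears in \cite{BCK,Liu}.

The main point, in Section \ref{sec:tau}, is that the zeros of $\tau$ solve the equilibrium
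equations. Here we use two known ideas from integrable systems. The first is the condition on the
poles of a KdV potential, due to Airault, McKean and Moser \cite{AMM} and to Duistermaat and
Gr\"unbaum \cite{DG}. The second is the construction of solitons on an elliptic background
\cite{KM,LZ}. Section \ref{sec:qm} proves Theorem \ref{thm:qm}. Its spectral parameter
$\wp-4G_2$ also occurs in Oberdieck's conjectural formulas for descendent invariants of K3
surfaces \cite{Ob}. The last section lists explicit formulas.

\section{Curves on Hirzebruch surfaces}\label{sec:hirz}

\subsection{A coefficient formula}
For $n\ge0$, take variables $s_0,\dots,s_n$ and put
$$x_i=z^{i-1}s_0s_1\cdots s_{i-1}\quad(1\le i\le n+1),$$
$$\pi_1=\sum_{i=1}^{n+1}x_i,\qquad \pi_k=\sum_{i=1}^nx_i^k\quad(k\ge2),\qquad
\pi^\alpha=\prod_k\pi_k^{\alpha_k},$$
$$U_n=\sum_{k\ge1}y_k\pi_k+\frac1z\sum_{1\le i<j\le n}f(x_j/x_i)
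+\frac1z\sum_{i=1}^n\frac{x_{n+1}}{x_i},\qquad \Phi_l=s_l\frac{\partial U_n}{\partial s_l}.$$
These are power series in $s_0,\dots,s_n$. Square brackets denote the coefficient of a monomial.

Let $\FF_r$ be the Hirzebruch surface with fibre $F$ and section $E$, where $E^2=-r$. Let
$L=n(E+rF)+dF$, so that $LE=d$, and put $d_l=d+lr$.

Vakil's invariant $N^{L,g}(\alpha,\beta)$ counts reduced curves in $|L|$ of geometric genus $g$
which have contacts $(\alpha,\beta)$ along $E$ and pass through
$\Upsilon=-(K+E)L+|\beta|+g-1$ general points, where $|\beta|=\sum_{k\ge1}\beta_k$. In this
subsection we denote it by $N^\delta(\alpha,\beta)$, with $\delta=p_a(L)-g$. For sufficiently
ample $L$ this is the number defined in the introduction. For $\Upsilon>0$,
\cite[Theorem 1.1]{Va} states that
\begin{equation}\label{eq:vakil}
\begin{split}
N^{L,g}(\alpha,\beta)={}&\sum_{\beta_k>0}kN^{L,g}(\alpha+1_k,\beta-1_k)\\
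&+\sum\binom\alpha{\hat\alpha}\binom{\hat\beta}\beta\prod_kk^{\hat\beta_k-\beta_k}\,
N^{L-E,\hat g}(\hat\alpha,\hat\beta).
\end{split}
\end{equation}
Here $1_k$ is the $k$th unit sequence. The second sum is over $\hat\alpha\le\alpha$ and
$\hat\beta\ge\beta$ with $\sum k(\hat\alpha_k+\hat\beta_k)=d+r$, and
$g-\hat g=|\hat\beta-\beta|-1$. Every term on the right has $\Upsilon-1$ point conditions.

\begin{prop}\label{prop:coef}
For $(\FF_r,E,L)$ we have
$$\sum_{\delta,\beta}N^\delta(\alpha,\beta)z^\delta y^\beta
=[s_0^{d_0}\cdots s_n^{d_n}]\ \frac{\pi^\alpha}{\prod_{l=0}^n(1-\Phi_l)}.$$
\end{prop}

\begin{proof}
First set $z=1$ and treat $y_1$ as a variable. We claim that the invariant with $\Upsilon=n+m$
equals
\begin{equation}\label{eq:unscaled}
[v^my^\beta s_0^{d_0}\cdots s_n^{d_n}]\ \pi^\alpha\prod_{l=0}^n(1-v\Phi_l)^{-1}.
\end{equation}
For $n=0$ the curves are unions of $d$ fibres. Both numbers are then $1$ if $\alpha_1+\beta_1=d$
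and $m=\beta_1$, and $0$ otherwise.

For $n\ge1$ we check \eqref{eq:vakil}. Write
$$(1-v\Phi_0)^{-1}=v\Phi_0(1-v\Phi_0)^{-1}+1 .$$
Since $\Phi_0=\sum ky_k\pi_k$, the first summand gives the first sum in \eqref{eq:vakil}. For the
second summand use the coordinates $x_i$, in which
$$s_0^{d_0}\cdots s_n^{d_n}=(x_1\cdots x_n)^{-r}x_{n+1}^{d_n},\qquad
\Phi_l=\sum_{j>l}x_j\frac{\partial U_n}{\partial x_j}.$$
Form $\hat\pi_k$ and $U_{n-1}$ from $x_2,\dots,x_{n+1}$. Then
$$\pi_k=x_1^k+\hat\pi_k,\qquad U_n=\sum_ky_kx_1^k+U_{n-1}\big|_{y_k\mapsto y_k+kx_1^{-k}}.$$
Expanding $\prod(x_1^k+\hat\pi_k)^{\alpha_k}$ and $\prod(y_k+kx_1^{-k})^{\hat\beta_k}$ gives the
weights in the second sum of \eqref{eq:vakil}. The exponent of $x_1$ equals $-r$ exactly when
$\sum k(\hat\alpha_k+\hat\beta_k)=d+r$. The claim follows by induction on $\Upsilon$.

By Riemann--Roch, $\Upsilon=\dim|L|-\delta-d+|\beta|$, and $\dim|L|=n+\sum_{l\ge0}d_l$. Hence
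$\delta=\sum_{l\ge1}d_l+|\beta|-m$. Now substitute $v=1/z$, $y_k\mapsto zy_k$ for $k\ge1$, and
$s_l\mapsto zs_l$ for $l\ge1$. This multiplies the term \eqref{eq:unscaled} by $z^\delta$.
Finally set $y_1=1$.
\end{proof}

\subsection{One blowup}
The next statement is used only to identify $B_1$ and $B_2$. For $0<m<\min(n,d)$, remove from the
rectangle $[0,d]\times[0,n]$ a corner triangle with legs $m$. The resulting pentagon defines the
blowup $\widehat S$ of $\FF_0$ at a point, together with a line bundle $\widehat L$. This is the
pullback of $L$ minus $m$ times the exceptional curve.

\begin{prop}\label{prop:blow}
Fix $\delta$, and let $m$, $n-m$ and $d-m$ be sufficiently large. Then the number of
$\delta$-nodal curves in $|\widehat L|$ through $\dim|\widehat L|-\delta$ general points is
$$[z^\delta s_0^d\cdots s_n^d]\ \frac{z^{-\binom m2}e_m(x_1,\dots,x_n)}
{\prod_{l=0}^n(1-\Phi_l^\circ)},$$
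where $e_m$ is the elementary symmetric polynomial.
\end{prop}

\begin{proof}
We use the floor diagram theorem of Brugall\'e and Mikhalkin \cite[Theorem 3.6]{BM}, in the form
of \cite[Section 2]{AB}. For this pentagon it expresses the number as a weighted count of the
following diagrams. There are floors $1,\dots,n$, a subset $J$ of $m$ floors, and edges $i\to j$
with $0\le i<j\le n+1$ and positive integer weights. Exactly $d-m$ edges start at $0$ and $d$ edges
end at $n+1$. These have weight one, and none joins $0$ to $n+1$. At a floor, the outgoing weight
minus the incoming weight is $1$ if the floor is in $J$, and $0$ otherwise. The floors and edges
are linearly ordered, compatibly with the order of the floors and the directions of the edges.
Their total number is $\dim|\widehat L|-\delta$. A diagram counts with the product of the squares
of its weights.

Such a diagram consists of one word for each gap $l=0,\dots,n$, whose letters are edges $i\to j$
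with $i\le l<j$. Represent an edge of weight $k$ by $z^{-1}k^2(x_j/x_i)^k$ if $i\ge1$, and by
$x_j$ if $i=0$. The sum of the letters for the gap $l$ is $\Phi_l^\circ-x_{n+1}$. The term
$x_{n+1}$ is divisible by $z^n$, so including it does not affect the stated coefficient.

The conditions on the weights say that $\prod_{j\in J}x_j$ times all the letters is a scalar
multiple of $x_{n+1}^d$. There are $\mu=(n+1)d-\binom{m+1}2-\delta$ edges. So this product
contains $z$ to the power $nd-\mu+(d-m)=\delta+\binom m2$.
\end{proof}

\section{The equilibrium equations}\label{sec:equi}

Give $z$ degree $1$ and $y_k$ degree $k-1$. Each graded piece of $\QQ[[z,y]]$ has finite dimension.
We fix $M$, and write $\equiv$ for equality up to terms of degree greater than $M$.

\subsection{Locality}
Besides $U_n$, consider the series
$$U_\infty=\sum_{k,i\ge1}y_kx_i^k+\frac1z\sum_{1\le i<j}f(x_j/x_i)$$
in $s_0,s_1,\dots$, and define its $\Phi_l$ in the same way. Both $U_n$ and $U_\infty$ have the
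following properties.
\begin{enumerate}
\item[(a)] The part of degree $0$ in $z,y$ is $\sum s_l$.
\item[(b)] A term of degree $j$ in $z,y$ is a monomial of degree $j+1$ in the $s_l$, and the
indices occurring in it form an interval.
\item[(c)] A term which contains some $y_k$ with $k\ge2$ also contains $s_0$.
\end{enumerate}
Therefore the \emph{equilibrium equations}
\begin{equation}\label{eq:equi}
\Phi_l=1\quad\text{for all }l
\end{equation}
read $s_l=1-(\text{terms of positive degree})$. Iteration gives their unique solution
$\bar s_l\in\QQ[[z,y]]$. Let $\bar x_i$ be the corresponding values of $x_i$, and put
$$h=\Big(s_m\frac{\partial\Phi_l}{\partial s_m}(\bar s)\Big)_{l,m}.$$
This matrix is symmetric, and its part of degree $0$ is the identity.

\begin{lemm}\label{lem:local}
Up to terms of degree greater than $M$, the series $\bar s_l$ and $(\log h)_{ll}$ are independent
of $y$ if $l>M$, and are the same for $U_n$ and $U_\infty$ if $l<n-M$.
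\end{lemm}

\begin{proof}
The iteration writes $\bar s_l-1$ as a sum of products of coefficients of terms of positive degree.
In each product, the index intervals of these terms have a connected union containing $l$.
Expanding $(\log h)_{ll}$ in powers of $h-1$ gives a sum of the same kind. By (b), a term of
degree $j$ has an interval of length at most $j$. So products of degree at most $M$ only use terms
with indices in $[l-M,l+M]$. The first claim now follows from (c). The second holds because $U_n$
and $U_\infty$ have the same terms in $s_0,\dots,s_{n-1}$.
\end{proof}

For $U_\infty$ we may therefore define
\begin{equation}\label{eq:H}
H=\exp\sum_{l\ge0}\big((\log h)_{ll}-(\log h^\circ)_{ll}\big).
\end{equation}
Let $h^{(N)}$ be the Hessian, in $\log s_0,\dots,\log s_{N-1}$, of the part of $U_\infty$ that
involves only $x_1,\dots,x_N$. We evaluate it at the solution for $U_\infty$. The same proof shows
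that, up to degree $M$, the entry $(\log h^{(N)})_{ll}$ is independent of $y$ for $l>M$ and equals
$(\log h)_{ll}$ for $l<N-M$. Hence
\begin{equation}\label{eq:HN}
H=\lim_{N\to\infty}\det h^{(N)}/(\det h^{(N)})^\circ .
\end{equation}
In Section \ref{sec:proof} we identify this with the limit in Theorem \ref{thm:main}.

\subsection{Evaluation by a residue}

\begin{lemm}\label{lem:res}
Fix $n$ and a series $G\in\QQ[s_0,\dots,s_n][[z,y]]$. For all sufficiently large
$d_0,\dots,d_n$,
$$[s_0^{d_0}\cdots s_n^{d_n}]\ \frac G{\prod_l(1-\Phi_l)}\equiv
\frac{G(\bar s)}{\det h}\prod_l\bar s_l^{\,-d_l}.$$
\end{lemm}

\begin{proof}
Truncate $G$ and $\Phi_l$ in degree $M$, so that they are polynomials in finitely many variables.
By (a), each coefficient of $G/\prod(1-\Phi_l)$ with respect to $z,y$ is a polynomial in $s$
divided by powers of the $1-s_l$. Take the finitely many coefficients of degree at most $M$ and
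multiply them by $\prod s_l^{-d_l-1}ds_l$. For large $d_l$ the resulting forms have no pole at
$s_l=\infty$. The residue theorem in each variable shows that the left side is congruent to
$$\frac1{(2\pi i)^{n+1}}\oint_{|s_l-1|=1/2}G\prod_l\frac{ds_l}{s_l^{d_l+1}(\Phi_l-1)}.$$
For small complex $z,y$, the map $(\Phi_l-1)_l$ is a small perturbation of $(s_l-1)_l$. The
integral is then the local residue at its unique zero $\bar s$ in the polydisc. This residue is
$G\prod s_l^{-d_l-1}/\det(\partial\Phi_l/\partial s_m)$, evaluated at $\bar s$.
\end{proof}

\begin{prop}\label{prop:series}
In terms of the solution of \eqref{eq:equi} for $U_\infty$,
$$P_k=\sum_{i\ge1}\bar x_i^k,\qquad A_6=\prod_{l\ge0}\frac{\bar s_l^\circ}{\bar s_l},\qquad
\frac{A_5}{A_7}=\prod_{l\ge0}\Big(\frac{\bar s_l}{\bar s_l^\circ}\Big)^l,\qquad A_7^2=H .$$
\end{prop}

\begin{proof}
Fix $\alpha$ and $r$. Choose $n>2M$ large, and then $d$ large. The bundle $L$ on $\FF_r$ is
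$\min(n,d)$-very ample, so \eqref{eq:tzeng} counts curves in all degrees up to $M$. Apply
Proposition \ref{prop:coef} and Lemma \ref{lem:res}, and divide by the same formula for $\alpha=0$
and $y=0$. Since $E^2=-r$ and $EK=r-2$, we obtain
$$\Big(\frac{A_7}{A_5}\Big)^rA_6^d\,A_7^{-2}\prod_kP_k^{\alpha_k}\equiv
\pi^\alpha(\bar s)\,\frac{\det h^\circ}{\det h}
\prod_{l=0}^n\Big(\frac{\bar s_l^\circ}{\bar s_l}\Big)^{d+lr}.$$
By Lemma \ref{lem:local}, we may replace the solution for $U_n$ by that for $U_\infty$, and the
ratio of determinants by $H^{-1}$. Now compare $d$ with $d+1$, $r=0$ with $r=1$, and $\alpha=0$
with $\alpha=1_k$. This proves the four identities up to degree $M$, and $M$ is arbitrary.
\end{proof}

\section{The tau function}\label{sec:tau}

\subsection{The change of variables}

\begin{lemm}\label{lem:change}
The series $Y_1/q$ is a unit with constant term $1$, and \eqref{eq:change} defines an isomorphism
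$\QQ[[z,y]]\to\QQ[[q,c]]$. It preserves the degree filtration if $\deg q=1$ and $\deg c_k=k-1$.
\end{lemm}

\begin{proof}
Since $\tau=1-t$ at $q=0$, each $Y_k$ is divisible by $q$. Give $t$ degree $1$. Every term of
$\tau$, and hence of $\log\tau$, has nonnegative total degree. So $Y_k$ starts in degree at least
$k$. Its part of degree $k$ comes from the part of $\tau$ of total degree $0$. That part of $Y_k$
equals $q$ for $k=1$. For $k\ge2$ it equals $q(-k^2c_k+Q_k)$, where $Q_k$ is a polynomial in
$q,c_2,\dots,c_{k-1}$. Thus $z$ and $y_k$ have leading parts $q$ and $-k^2c_k+Q_k$. The associated
graded map is triangular, so it is an isomorphism.
\end{proof}

\subsection{Zeros of $\tau$}\label{sec:zeros}
An identity in $\QQ[[q,c]]$ can be checked after setting $c_k=0$ for $k>k_0$, for each $k_0\ge2$.
We do this, and regard $(q,c)$ as a point of a small complex polydisc with $q\ne0$. Then $\tau$ is
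holomorphic for $t\ne0$, and \eqref{eq:logtau} is the Laurent expansion of $\log\tau$ on
$|t|=1/2$. Put
$$u=-(\log\tau)'',\qquad u_0=-(\log\theta)''.$$
We use the standard formulas
$$\theta(t)=\prod_{i\ge1}(1-q^i)(1-q^{i-1}t)(1-q^i/t),\qquad \theta(t/q)=-(t/q)\,\theta(t).$$
The second one shows that $\rho=\tau/\theta$ and $u$ satisfy
\begin{equation}\label{eq:shift}
\rho(t/q;c)=\rho(t;\zeta c),\qquad u(t/q;c)=u(t;\zeta c).
\end{equation}

\begin{lemm}\label{lem:factor}
The zeros of $\tau$ in $|t|\ge1/2$ are the points $1/w_i$, and they are simple. Moreover
$$p_k=\sum_{i\ge1}w_i^k,\qquad C=\prod_{i\ge1}\frac{(1-q^i)q^{i-1}}{w_i},$$
$$u(t)=\sum_{k\ge1}Y_kt^{-k}+\sum_{i\ge1}f(w_it)\quad\text{for }|t|\ge1/2 .$$
\end{lemm}

\begin{proof}
Shrink the polydisc so that $|q|$, $|q^k\xi_k^2|$ and $|w-1|$ are less than $1/4$, and so that
$|\rho-1|<1$ on $|t|=1/2$. By \eqref{eq:shift}, the last inequality holds on every circle
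$|t|=|q|^{-m}/2$, and $\rho\to1$ on these circles as $m\to\infty$. By Rouch\'e's theorem, $\tau$
has exactly one zero between consecutive circles. By \eqref{eq:shift} these zeros are the $1/w_i$.

It follows that
$$Q(t)=\frac{\tau(t)}{\prod_i(1-w_it)}
=\rho(t)\prod_{i\ge1}(1-q^i)(1-q^i/t)\,\frac{1-q^{i-1}t}{1-w_it}$$
is holomorphic and has no zeros for $|t|\ge1/2$. We have $q^{i-1}/w_i=1+O(4^{-i})$, so the last
fraction is $1+O(4^{-i})$ uniformly on all the circles. By dominated convergence, $Q$ tends to
$\prod(1-q^i)q^{i-1}/w_i\ne0$ along them. By the maximum principle $Q$ is bounded, so it extends
to $t=\infty$ with this value. Hence $\log Q$ is a power series in $1/t$. Comparison with
\eqref{eq:logtau} gives the three formulas.
\end{proof}

Write $t=e^\sigma$, so that a prime is $d/d\sigma$.

\begin{lemm}\label{lem:locus}
In the coordinate $\varepsilon=\log(w_it)$, the expansion of $u$ at $t=1/w_i$ has the form
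$\varepsilon^{-2}+v_0+O(\varepsilon^2)$.
\end{lemm}

\begin{proof}
The zero is simple, so $u=\varepsilon^{-2}+v_0+v_1\varepsilon+\cdots$, and we must show that
$v_1=0$. By continuity we may assume that $c_2,\dots,c_{k_0}$ are nonzero. We may also assume that
$\theta(1/w_i)\ne0$. Indeed, $\partial\tau(1)/\partial c_2=q\,\theta(\xi_2^2)\ne0$ at $c=0$, so
$w$ is not constant in $c$.

\textbf{Step 1.} We write $\tau$ as a determinant. Let $\vartheta(\sigma)=e^{-\sigma/2}\theta(e^\sigma)$
be the odd theta function, and put
$$Z=\frac{\vartheta'}\vartheta,\qquad
\mathcal F(\sigma,a)=\frac{\vartheta'(0)\,\vartheta(\sigma+a)}{\vartheta(\sigma)\vartheta(a)}.$$
We have $u_0=\wp(\sigma)+2G_2$, where $\wp$ has periods $2\pi i$ and $\log q$. The points
$\sigma_k=\log\xi_k$ satisfy $Z(\sigma_k)=k/2$. For $2\le k,l\le k_0$, define
$$\varphi_k=e^{-k\sigma/2}\mathcal F(\sigma,\sigma_k),\qquad
\Omega_{kl}=e^{-(k+l)\sigma/2}\mathcal F(\sigma,\sigma_k+\sigma_l).$$
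Then, with $\lambda_k=\wp(\sigma_k)-4G_2$,
\begin{equation}\label{eq:lame}
\varphi_k''=(2u_0+\lambda_k)\varphi_k,\qquad \Omega_{kl}'=-\varphi_k\varphi_l .
\end{equation}
The first equation is Hermite's solution of the Lam\'e equation \cite[Chapter XXIII]{WW}. The
second is the classical addition formula
$$\mathcal F(\sigma,a)\mathcal F(\sigma,b)
=\mathcal F(\sigma,a+b)\big(Z(\sigma)+Z(a)+Z(b)-Z(\sigma+a+b)\big).$$
Frobenius' determinant formula \cite{Fr} gives
$$\det\big(\mathcal F(\sigma,\sigma_k+\sigma_l)\big)_{k,l\in I}
=\frac{\vartheta(\sigma+2\sum_{k\in I}\sigma_k)}{\vartheta(\sigma)}
\prod_{k\in I}\frac{\vartheta'(0)}{\vartheta(2\sigma_k)}
\prod_{\substack{k,l\in I\\k<l}}\frac{\vartheta(\sigma_k-\sigma_l)^2}{\vartheta(\sigma_k+\sigma_l)^2}.$$
Let $b$ be the diagonal matrix with entries $qc_k\theta(\xi_k^2)/\vartheta'(0)$. Expanding in
principal minors and comparing with \eqref{eq:tau}, we find $\tau=\theta\cdot\det(1+b\,\Omega)$.

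\textbf{Step 2.} We construct meromorphic eigenfunctions for $u$, by the usual binary Darboux
transformation. By \eqref{eq:lame}, the function
$\varphi_k'\varphi_l-\varphi_k\varphi_l'+(\lambda_k-\lambda_l)\Omega_{kl}$ is constant. Under
$\sigma\mapsto\sigma+\log q$ it is multiplied by $q^{-(k+l)/2}/(\xi_k\xi_l)\ne1$, so it vanishes.
With $W=b^{-1}+\Omega$ and $\Lambda=\operatorname{diag}(\lambda_k)$, we thus have
$$W'=-\varphi\varphi^{T},\qquad \varphi'\varphi^{T}-\varphi(\varphi')^{T}=W\Lambda-\Lambda W .$$
Put $\psi=W^{-1}\varphi$ and $\nu=\varphi^T\psi=-(\log\det W)'$. By Step 1, $u=u_0+\nu'$.
Differentiating $W\psi=\varphi$ gives $W\psi'=\varphi'+\nu\varphi$. Differentiating again gives
$$W\psi''=\varphi''+2\nu'\varphi+\big(\varphi'\varphi^T-\varphi(\varphi')^T\big)\psi
=W(2u+\Lambda)\psi .$$
So $\psi_k''=(2u+\lambda_k)\psi_k$ for each $k$.

\textbf{Step 3.} At $\varepsilon=0$ the function $\nu$ has a pole and $\varphi$ is regular. Hence
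some $\psi_k$ has a pole. The local exponents of its equation are $-1$ and $2$, so up to a scalar
$\psi_k=\varepsilon^{-1}+a_0+a_1\varepsilon+\cdots$. Comparing the coefficients of
$\varepsilon^{-2}$ in the equation gives $a_0=0$. Comparing the constant terms then gives $v_1=0$.
\end{proof}

\begin{prop}\label{prop:solve}
Under \eqref{eq:change}, the solution of \eqref{eq:equi} for $U_\infty$ is $\bar x_i=(Y_1/z)\,w_i$.
\end{prop}

\begin{proof}
Put $x_i=(Y_1/z)w_i$. The corresponding values $s_0=Y_1w_1/z$ and $s_l=w_{l+1}/(zw_l)$ are power
series with constant term $1$. By \eqref{eq:change} we have $zy_kx_i^k=Y_kw_i^k$, so
$$z\Phi_l=\sum_{j>l}\sum_{k\ge1}kY_kw_j^k+\sum_{1\le i\le l<j}f'(w_j/w_i).$$
Since $f'(1/t)=-f'(t)$, it follows that for $i\ge1$
$$z(\Phi_i-\Phi_{i-1})=-\sum_kkY_kw_i^k+\sum_{j\ne i}f'(w_j/w_i).$$
By Lemma \ref{lem:factor}, the right side is the derivative of $u(t)-f(w_it)$ at $t=1/w_i$. The
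function $f(e^\varepsilon)$ is even, so this derivative vanishes by Lemma \ref{lem:locus}.

Thus $\Phi_l$ does not depend on $l$. Let $l\to\infty$. Since $w_i/q^{i-1}\to1$, the common value
of $z\Phi_l$ is
$$\sum_{m\ge1}mf'(q^m)=\sum_{m,k\ge1}mk^2q^{mk}=\dot G_2=z .\qedhere$$
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:proof}
We insert Proposition \ref{prop:solve} into Proposition \ref{prop:series}, and use Lemma
\ref{lem:factor}. This gives $P_k=(Y_1/z)^kp_k$ at once. Next,
$$\prod_{l<N}\bar s_l=\frac{Y_1w_N}{z^N},\qquad
\prod_{l<N}\bar s_l^{\,l}=z^{-\binom N2}\prod_{i<N}\frac{w_N}{w_i}.$$
For large $N$ we have $w_N/q^{N-1}\equiv1$. Dividing by the values at $y=0$, we obtain
$$A_6=Y_1^\circ/Y_1,\qquad A_5/A_7=\prod_iw_i^\circ/w_i=C/C^\circ .$$
The change of coordinates from $\log s_0,\dots,\log s_{N-1}$ to $\log x_1,\dots,\log x_N$ is affine
with determinant $1$. In the latter coordinates, $zh^{(N)}$ becomes the matrix which defines $H_N$.
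So \eqref{eq:HN} is the limit in the theorem, and it equals $A_7^2$.

It remains to identify $C^\circ$ and $Y_1^\circ$. Take $r=0$ and $m$ large, then $n>m+2M$ large,
and then $d$ large. Propositions \ref{prop:coef} and \ref{prop:blow} and Lemma \ref{lem:res} give
$$\frac{T(\widehat S,\widehat L)}{T(\FF_0,L)}\equiv z^{-\binom m2}e_m(\bar x_1^\circ,\dots,\bar x_n^\circ).$$
Up to degree $M$, the quotient $e_m(x)/(x_1\cdots x_m)$ only involves the ratios
$x_{l+1}/x_l=zs_l$ with $|l-m|\le M$. By Lemma \ref{lem:local} we may therefore use the solution
for $U_\infty$. For large $m$ these ratios are congruent to $q$. So the quotient is congruent to
the generating series of partitions, $\prod(1-q^i)^{-1}$. The product formula for $C$ now gives
$$\frac{T(\widehat S,\widehat L)}{T(\FF_0,L)}\equiv
\Big(\frac qz\Big)^{\binom{m+1}2}\frac{(Y_1^\circ/q)^m}{C^\circ}.$$
By \eqref{eq:gyz}, the left side equals $(q/z)^{\binom{m+1}2}B_2^m/B_1$. Comparing $m$ with $m+1$
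and letting $M\to\infty$, we get $B_2=Y_1^\circ/q$ and $B_1=C^\circ$. \qed

\medskip
Corollary \ref{cor:cy} is the case $D=-K$ of the theorem, combined with \eqref{eq:gyz}.

\begin{proof}[Proof of Corollary \ref{cor:ch}]
The displayed series is $T_\alpha(\PP^2,\text{line},\mathcal O(d))$. Fix $\delta$, $\alpha$ and
$\beta_2,\beta_3,\dots$, and let $\beta_1$ vary with $d$. The stated coefficient is a polynomial in
$\beta_1$, and it equals $N^{d,\delta}(\alpha,\beta)$ for large $\beta_1$.

For $|\beta|\ge\delta$, the invariant is $(|\beta|-\delta)!/\beta_1!$ times a polynomial in
$\beta_1$. This is \cite[Theorem 1.1]{Bl} for $\delta\ge1$, and it is classical for $\delta=0$. So
throughout this range the invariant is given by one rational function of $\beta_1$. That function
agrees with our polynomial at infinitely many points, and hence everywhere.
\end{proof}

\section{Conservation laws and quasimodularity}\label{sec:qm}

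\begin{proof}[Proof of Theorem \ref{thm:qm}]
\textbf{Step 1.} We prove \eqref{eq:integrals}. By \eqref{eq:logtau} and Theorem \ref{thm:main},
$\widetilde u(t)=u(Y_1t/z)$. So it is enough to compute $\langle R_m(u)\rangle$. In the setting of
Section \ref{sec:zeros}, this is the mean value of $R_m(u)$ on $|t|=1/2$.

Differentiating \eqref{eq:GD} gives
$$4R_{m+1}'=R_m'''-8uR_m'-4u'R_m .$$
We claim that at each pole $1/w_i$ of $u$,
$$R_m=a\varepsilon^{-2}+a_0+a_1\varepsilon+\cdots,$$
with no term in $\varepsilon^{-1}$. This holds for $R_0=1$. If it holds for $m$, then Lemma
\ref{lem:locus} gives
$$4R_{m+1}'=(-24+16+8)a\,\varepsilon^{-5}+(16av_0+8a_0)\varepsilon^{-3}
+(-8+8)a_1\varepsilon^{-2}+O(\varepsilon^{-1}).$$
Since $R_{m+1}$ is meromorphic, the claim holds for $m+1$.

Thus $R_m\,d\sigma$ has no residues in $|t|\ge1/2$, and $R_m$ has the same mean value on all the
circles $|t|=|q|^{-j}/2$. By \eqref{eq:shift}, $\langle R_m(u)\rangle$ is unchanged by
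$c\mapsto\zeta c$. Iterating, we find $\langle R_m(u)\rangle=\langle R_m(u_0)\rangle$.

We have $u_0=\wp+2G_2$ and $(\wp')^2=4\wp^3-20G_4\wp-\frac73G_6$. Substitution in \eqref{eq:GD}
shows that
\begin{equation}\label{eq:Rlame}
R(u_0)=(\lambda+6G_2-u_0)\sqrt{\frac{\lambda}{X^3-5G_4X-\frac7{12}G_6}}\,.
\end{equation}
Since $\langle u_0\rangle=0$, this proves \eqref{eq:integrals}.

\textbf{Step 2.} We solve for the $P_k$. Let $I_m\in\QM$ be the coefficient of $\lambda^{-m}$ in
\eqref{eq:integrals}; it has weight $2m$. The polynomial $R_{m+1}$ has weight $2m+2$ when the $j$th
derivative of $u$ has weight $j+2$. It contains $u^{m+1}$ with the nonzero coefficient
$2^{m+1}\binom{-1/2}{m+1}$, and all its other terms have at most $m$ factors.

Regard the $P_k$ as indeterminates. The part of $\langle R_{m+1}(\widetilde u)\rangle$ which is
free of $y_2,y_3,\dots$ is a linear combination of products $\prod_iz^{k_i}P_{k_i}$ with
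$\sum(k_i+1)\le m+1$. The product $z^mP_m$ arises only from $u^{m+1}$. Therefore, for $m\ge1$,
$$I_{m+1}=\kappa_mz^mP_m+(\text{a polynomial in }zP_1,\dots,z^{m-1}P_{m-1})
+\sum_{y^\beta\ne1}y^\beta Q_{m,\beta}.$$
Here $\kappa_m$ is a nonzero rational number, and each $Q_{m,\beta}$ is a polynomial in $z$ and
finitely many $P_k$.

Use induction on the degree of $y^\beta$, and for fixed degree on $m$. The equations then determine
the coefficient of $y^\beta$ in $P_m$ as a polynomial in $z^{\pm1}$ and the $I_j$. At $y=0$ they
show that $z^mP_m^\circ$ lies in $\QM$ and has weight at most $2m+2$. This proves (1), and the
assertions about $P_k$ in (3).

\textbf{Step 3.} We prove (2). Work with $U_n$. Let $\nabla=(s_l\partial_{s_l})_l$, and let
$\mathbf 1$ be the vector of ones. By property (b),
$\mathbf 1^T\nabla\Phi_l=(1+\cE)\Phi_l$ as series in $s,z,y$. Likewise
$\mathbf 1^T\nabla\pi_k=(k+\cE)\pi_k$. Applying $\partial_{y_k}$ and $\cE$ to the equations
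$\Phi_l(\bar s)=1$ gives
$$h\,\partial_{y_k}\log\bar s=-\nabla\pi_k,\qquad h\,(\mathbf 1+\cE\log\bar s)=\mathbf 1 .$$
Since $h$ is symmetric,
$$-\partial_{y_k}\sum_l\log\bar s_l=(\mathbf 1+\cE\log\bar s)^T\nabla\pi_k
=(k+\cE)\big(\pi_k(\bar s)\big).$$
Let $n\to\infty$ and apply Proposition \ref{prop:series}.

\textbf{Step 4.} We have $A_6^\circ=1$. By Steps 2 and 3, the assertion about $A_6$ follows once we
show that $dI_m/dz\in\QM$. The variational derivative of $\langle R_{m+1}\rangle$ is
$-(2m+1)R_m$ \cite{GD}, so
$$\dot I_{m+1}=-(2m+1)\langle R_m(u_0)\,\dot u_0\rangle .$$
By \eqref{eq:Rlame}, $R_m(u_0)=I_m+J_mu_0$ with $J_m\in\QM$. The expansion
$u_0=\sum_{k\ne0}kt^k/(1-q^k)$ gives $\langle\dot u_0\rangle=0$ and $\langle u_0^2\rangle=2z$.
Hence $dI_{m+1}/dz=-(2m+1)J_m$.
\end{proof}

\section{Formulas}

\subsection{Smooth curves}
At $z=0$ the first equilibrium equation reads $\sum ky_ka^k=1$, where $a=\bar x_1$. Theorem
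\ref{thm:main} becomes
$$T_\alpha|_{z=0}=a^{\sum k\alpha_k-LD}\Big(\sum_kk^2y_ka^k\Big)^{D(D+K)/2}.$$
Lagrange inversion turns this into De Jonqui\`eres' formula.

\subsection{The first quasimodular coefficients}
The equation $\langle R_2(\widetilde u)\rangle=I_2$ says that $\sum ky_kP_k=1$. The next two
integrals are
$$\langle R_3\rangle=-\tfrac58\big\langle(u')^2+4u^3\big\rangle,\qquad
\langle R_4\rangle=\tfrac7{32}\big\langle(u'')^2+20u(u')^2+20u^4\big\rangle .$$
They give
$$P_2^\circ=\frac{3\dot G_4-4\ddot G_2+\dot G_2}{12\,\dot G_2^{\,2}}=1-2z+14z^2+\cdots,$$
$$[y_2]\log A_6=\frac{24G_2+1}{12\,\dot G_2},\qquad
[y_3]\log A_6=\frac{(24G_2+1)(6G_2+1)-18\,\dot G_2}{30\,\dot G_2^{\,2}} .$$
For example, on every surface $T(S,L)P_2^\circ$ is the generating series of nodal curves with a
given tangent direction at a given point.

\subsection{Numerical checks}
Modulo $z^2$, the terms linear in $y_2$ and $y_3$ are
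\begin{align*}
\log A_6&=(2-6z)y_2+(3-12z)y_3+\cdots,\\
\log(C/B_1)&=2z\,y_2+3z\,y_3+\cdots,\\
\log H&=(2-4z)y_2+(6-18z)y_3+\cdots .
\end{align*}
Corollary \ref{cor:ch} then gives $10$, $36$ and $21$ for the numbers of nodal cubics which are
tangent to a line at an assigned point, tangent at an unassigned point, and have a flex on the line
with the line as tangent. These agree with \cite{CH}.

Solving $Y_2=Y_3=0$ for the first terms of $c_2$ and $c_3$ gives
$$C^\circ=1-q-5q^2+39q^3+\cdots,\qquad Y_1^\circ/q=1+5q+2q^2+\cdots .$$
These are the expansions of $B_1$ and $B_2$ in \cite{Go}.

\subsection{A modular identity for log Calabi--Yau pairs}
At $c=0$ we have $\tau=\theta$, so $C=\prod(1-q^n)$ and $Y_k=kq^k/(1-q^k)$. This point corresponds
to $y_k=k(1-q)^kz^{k-1}/(1-q^k)$. With these weights and $D\in|-K|$, Corollary \ref{cor:cy} gives
$$T_0(S,D,L)=\frac{(\dot G_2/q)^{\chi(L)}\,(1-q)^{LD}\prod_{n\ge1}(1-q^n)^{K^2}}
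{(\Delta\ddot G_2/q^2)^{\chi(\mathcal O_S)/2}} .$$

\begin{thebibliography}{99}
\bibitem{AMM} H. Airault, H. P. McKean and J. Moser, \emph{Rational and elliptic solutions of the
Korteweg--de Vries equation and a related many-body problem}, Comm. Pure Appl. Math. 30 (1977).
\bibitem{AB} F. Ardila and F. Block, \emph{Universal polynomials for Severi degrees of toric
surfaces}, Adv. Math. 237 (2013).
\bibitem{BD} F. Bastianelli and T. Dedieu, \emph{The G\"ottsche conjecture and the
G\"ottsche--Yau--Zaslow formula}, arXiv:2611.20847.
\bibitem{Bl} F. Block, \emph{Relative node polynomials for plane curves}, J. Algebraic Combin. 36
(2012).
\bibitem{BCK} F. Block, S. J. Colley and G. Kennedy, \emph{Computing Severi degrees with long-edge
graphs}, arXiv:1303.5308.
\bibitem{BM} E. Brugall\'e and G. Mikhalkin, \emph{Floor decompositions of tropical curves: the
planar case}, Proceedings of the G\"okova Geometry-Topology Conference 2008.
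\bibitem{BL} J. Bryan and N. C. Leung, \emph{The enumerative geometry of K3 surfaces and modular
forms}, J. Amer. Math. Soc. 13 (2000).
\bibitem{CH} L. Caporaso and J. Harris, \emph{Counting plane curves of any genus}, Invent. Math.
131 (1998).
\bibitem{CP} Y. Cooper and R. Pandharipande, \emph{A Fock space approach to Severi degrees}, Proc.
Lond. Math. Soc. 114 (2017).
\bibitem{DG} J. J. Duistermaat and F. A. Gr\"unbaum, \emph{Differential equations in the spectral
parameter}, Comm. Math. Phys. 103 (1986).
\bibitem{Fr} G. Frobenius, \emph{\"Uber die elliptischen Functionen zweiter Art}, J. Reine Angew.
Math. 93 (1882).
\bibitem{GD} I. M. Gelfand and L. A. Dickey, \emph{Asymptotic behaviour of the resolvent of
Sturm--Liouville equations and the algebra of the Korteweg--de Vries equations}, Russian Math.
Surveys 30 (1975).
\bibitem{Ge} E. Getzler, \emph{Intersection theory on $\overline{\mathcal M}_{1,4}$ and elliptic
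Gromov--Witten invariants}, J. Amer. Math. Soc. 10 (1997).
\bibitem{Good} I. J. Good, \emph{Generalizations to several variables of Lagrange's expansion, with
applications to stochastic processes}, Proc. Cambridge Philos. Soc. 56 (1960).
\bibitem{Go} L. G\"ottsche, \emph{A conjectural generating function for numbers of curves on
surfaces}, Comm. Math. Phys. 196 (1998).
\bibitem{KST} M. Kool, V. Shende and R. P. Thomas, \emph{A short proof of the G\"ottsche
conjecture}, Geom. Topol. 15 (2011).
\bibitem{KM} E. A. Kuznetsov and A. V. Mikhailov, \emph{Stability of stationary waves in nonlinear
weakly dispersive media}, Soviet Phys. JETP 40 (1975).
\bibitem{LZ} X. Li and D.-j. Zhang, \emph{Elliptic soliton solutions: $\tau$ functions, vertex
operators and bilinear identities}, J. Nonlinear Sci. 32 (2022).
\bibitem{Liu} F. Liu, \emph{A combinatorial analysis of Severi degrees}, Adv. Math. 298 (2016).
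\bibitem{Ob} G. Oberdieck, \emph{On the descendent Gromov--Witten theory of a K3 surface}, arXiv
preprint (2023).
\bibitem{Tz1} Y.-j. Tzeng, \emph{A proof of the G\"ottsche--Yau--Zaslow formula}, J. Differential
Geom. 90 (2012).
\bibitem{Tz2} Y.-j. Tzeng, \emph{Enumeration of singular varieties with tangency conditions},
arXiv:1703.02513.
\bibitem{Va} R. Vakil, \emph{Counting curves of any genus on rational ruled surfaces},
arXiv:alg-geom/9709003; see also \emph{Counting curves on rational surfaces}, Manuscripta Math.
102 (2000).
\bibitem{WW} E. T. Whittaker and G. N. Watson, \emph{A course of modern analysis}, 4th ed.,
Cambridge University Press, 1927.
\end{thebibliography}

\end{document}
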